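\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\title{Character rigidity for compact simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diag}{diag}

\begin{document}

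\begin{abstract}
We classify the characters of compact simple Lie groups, regarded as abstract groups: every positive definite class function is the sum of a continuous one and one supported on the center. The same holds for simply connected anisotropic simple groups over all local fields. As applications we obtain operator-algebraic superrigidity, freeness of measure-preserving actions, and Schoenberg's theorem on spheres of dimension at least three without any regularity assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The characters of a compact connected Lie group have been known since the work of Weyl. That theory rests on integration, so it takes continuity, or at least measurability, for granted. For semi-simple groups, however, much of the topology is encoded in the group law. In 1933, van der Waerden \cite{vdw} proved that all finite-dimensional unitary representations of a compact semi-simple Lie group are continuous. This fails in infinite dimensions, even on separable Hilbert spaces, since $SO(3)$ acts faithfully on a countable set \cite{kallman,thomas}.

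Between these two cases lie the representations which generate a finite von Neumann algebra. Segal and von Neumann \cite{segneu} showed in 1950 that such a representation of a connected semi-simple Lie group is trivial, provided that it is measurable and that the group has no compact factor. For abstract groups, Thoma \cite{thoma} described these representations by means of the following notion.

\begin{defn}
A \emph{character} of a group $\Gamma$ is a function $\varphi\colon\Gamma\to\C$ which is constant on conjugacy classes and for which all matrices $(\varphi(g_j^{-1}g_i))_{i,j}$ are positive semi-definite. It is called
\begin{itemize}
\item \emph{normalized}, if $\varphi(e)=1$,
\item \emph{extremal}, if it is an extreme point of the set of normalized characters, and
\item \emph{induced from the center}, if it vanishes on all non-central elements.
\end{itemize}
No continuity or measurability is assumed, even if $\Gamma$ carries a topology.
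\end{defn}

Every finite-dimensional unitary representation gives a character, and so does every positive definite function on the center, extended by zero. One speaks of character rigidity if all extremal characters are of one of these two kinds.

Kirillov \cite{kir} established character rigidity for $SL_n(k)$, where $n\geq3$ and $k$ is an infinite field, and Bekka \cite{bekka1} for $SL_n(\Z)$ with $n\geq 3$. Peterson and Thom \cite{pt} treated $SL_2$ over infinite fields and over rings of $S$-integers with infinitely many units. Later, Bekka \cite{bekka2} covered the groups $\bG(k)^+$ for all \emph{isotropic} simple algebraic groups over infinite fields, which removes measurability from the theorem of Segal and von Neumann. All these proofs depend on unipotent subgroups, as does the extension of \cite{pt} to non-uniform lattices by Dogon, Glasner, Gorfine, Hanany and Levit \cite{dgghl}. A second line of work \cite{cp,pet,bh,bbhp,bbh} replaces unipotent elements by boundary theory and Property (T). It applies to lattices and to groups of points over global fields, all of which are countable.

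The anisotropic groups over local fields, that is, the compact ones, are covered by neither approach. They are uncountable, and their solvable subgroups are too small for the arguments of \cite{bekka1,pt}. To our knowledge, the classification of their characters was open in every case, beginning with $SO(3)$.

\vspace{0.2cm}

Our first aim is to solve this problem. We prove that \emph{every character of a compact connected simple Lie group is the sum of a continuous character and a character induced from the center}, see Theorem \ref{lie}. In Theorem \ref{padic} we prove the same for $SL_1(D)$, where $D$ is a central division algebra over any non-archimedean local field. Away from characteristic two, we cover all compact open subgroups of simply connected simple groups over such fields. Together with \cite{bekka2}, this settles character rigidity for the simply connected, absolutely almost simple groups over all local fields.

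The key idea is taken from the main proposition of \cite{pt}. There, one splits a representation of the $ax+b$ group into the part coming from translation invariant vectors and its complement. On the complement, an averaging trick of Bekka \cite[Lemma 16]{bekka1} makes the dilations mixing. A matrix coefficient that is constant along many almost orthogonal vectors then has to vanish. Although $SU(2)$ contains no $ax+b$ group, we find one among the symmetries of the kernel $\varphi(v^{-1}u)$. Identify $SU(2)$ with the unit sphere in $\R^4$, so that $\varphi(v^{-1}u)=f(\langle u,v\rangle)$ for some function $f$. For $x,y$ in the open unit disc, put
$$u=\big(x_1,x_2,\sqrt{1-|x|^2},0\big),\qquad v=\big(y_1,y_2,0,\sqrt{1-|y|^2}\big).$$
Then $\varphi(v^{-1}u)=f(x_1y_1+x_2y_2)$, and this expression is locally invariant under $GL_2(\R)$. In an ultrapower of $\R$, the triangular matrices infinitesimally close to the identity form an actual group of symmetries, and the argument of Peterson and Thom can be run on it.

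Three other ideas should be credited here. Lafforgue \cite{laff} and Lafforgue and de la Salle \cite{lds} discovered that kernels of this type satisfy uniform regularity estimates. Their estimates on spheres are proved by integration and apply to kernels already known to be continuous. Averaging a kernel over an amenable group is standard in the theory of Herz--Schur multipliers, cf.\ \cite{bf}. Finally, for non-archimedean groups of absolute rank at least two, and only there, we combine van der Waerden's commutator argument with the rigidity theorem for lattices with Property (T) from \cite{bbh}.

Our second aim is to draw some consequences. Let $G$ be a compact connected simple Lie group with trivial center. We show that the group von Neumann algebra of the discrete group $G$ is the only II$_1$-factor generated by a representation of $G$, and that all non-trivial ergodic measure-preserving actions of the abstract group $G$ are essentially free. We also determine all functions $f$ for which $f(\langle x,y\rangle)$ is positive definite on the sphere $S^d$, $d\geq3$. For continuous $f$ this is Schoenberg's theorem \cite{schoenberg}. Without regularity assumptions, an answer was known for the infinite-dimensional sphere \cite{cr}.

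\vspace{0.2cm}

Section \ref{rigidity} contains the main proposition and the classification of characters. Section \ref{super} deals with homomorphisms into finite von Neumann algebras and with actions on probability spaces. Spheres are the subject of Section \ref{spheres}.

\section{Character rigidity}\label{rigidity}

Throughout this section, $k$ is a local field and $\bG$ is a connected, simply connected, absolutely almost simple $k$-group with Lie algebra $\fg$. We fix a compact open subgroup $\Gamma\subset\bG(k)$ and denote its center by $C$. For $k=\R$, the groups $\Gamma$ are precisely the compact simply connected simple Lie groups.

We call a subset of $\Gamma$ \emph{generic} if it is the intersection of $\Gamma$ with a non-empty Zariski $k$-open subset of $\bG$. Generic sets are open, dense and of full Haar measure, see \cite[I.2.5]{margulis}. In particular, $\Gamma$ is Zariski dense, and $C$ is finite and central in $\bG$.

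\subsection{Generalities}

Given a character $\varphi$, we write $(\pi,\HH,\Omega)$ for its GNS-triple and set $M:=\pi(\Gamma)''$. The formula $\tau(x):=\langle x\Omega,\Omega\rangle$ defines a faithful normal trace on $M$. If a closed subspace of $\HH$ is invariant under both $\pi(\Gamma)$ and $\pi(\Gamma)'$, then the projection $z$ onto it is central in $M$. In this case $\varphi_z(g):=\tau(z\pi(g))$ is a character with GNS-space $z\HH$, and $\varphi=\varphi_z+\varphi_{1-z}$.

Recall also that for any group of unitaries, the projection of a vector onto the invariant vectors lies in the closed convex hull of its orbit. Indeed, it is the element of least norm in that set.

The first lemma is a form of \cite[Lemma 2.3]{pt}.

\begin{lem}\label{orth}
Let $\eta,\xi_1,\dots,\xi_n$ be vectors of norm at most one. Suppose that $|\langle\xi_i,\xi_j\rangle|\leq\varepsilon$ for $i\neq j$ and that $\langle\xi_i,\eta\rangle=c$ for all $i$. Then $|c|^2\leq \frac1n+\varepsilon$.
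\end{lem}

\begin{proof}
The average $\xi$ of the $\xi_i$ satisfies $\langle\xi,\eta\rangle=c$ and $\|\xi\|^2\leq\frac1n+\varepsilon$.
\end{proof}

The next two lemmas show that it is enough to understand a character on a generic set.

\begin{lem}\label{zariski}
A character of $\Gamma$ which vanishes on a generic set is induced from the center.
\end{lem}

\begin{proof}
We may assume that the character $\varphi$ is normalized. Let $\Sigma\subset\bG(\bar k)$ be the Zariski closure of $\{g\in\Gamma\mid\varphi(g)\neq0\}$. By assumption, $\Sigma\neq\bG(\bar k)$. For $h\in\Gamma$, let $[h]$ be its conjugacy class in $\bG(\bar k)$, and let $E(h)$ be the image of $\pi(h)$ under the trace-preserving conditional expectation onto the center of $M$. The element of least norm in the $\|\cdot\|_2$-closed convex hull of $\{\pi(\gamma h\gamma^{-1})\mid\gamma\in\Gamma\}$ is central and has the same expectation as $\pi(h)$. Hence, it equals $E(h)$.

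We claim that for all $n\geq 0$ and $g,h_1,\dots,h_n\in\Gamma$,
\begin{equation}\label{eqsupp}
\tau\big(\pi(g)E(h_1)\cdots E(h_n)\big)\neq0\quad\Longrightarrow\quad g[h_1]\cdots[h_n]\subset\Sigma.
\end{equation}
This is clear for $n=0$. Let $n\geq1$, denote the trace on the left by $c$, and put $w:=E(h_2)\cdots E(h_n)$. Choose a convex combination $y=\sum_i\lambda_i\pi(\gamma_ih_1\gamma_i^{-1})$ with $\|y-E(h_1)\|_2<|c|$. Since $E(h_1)$ is central, the same estimate holds for $\pi(\gamma)y\pi(\gamma)^*$, for every $\gamma\in\Gamma$. Thus, for every $\gamma$, one of the elements $\gamma\gamma_i$ lies in
$$\Xi:=\{x\in\Gamma\mid\tau(\pi(gxh_1x^{-1})w)\neq0\}.$$
So finitely many translates of $\Xi$ cover $\Gamma$. As $\bG$ is irreducible, $\Xi$ is Zariski dense. By induction, $gxh_1x^{-1}[h_2]\cdots[h_n]\subset\Sigma$ for all $x\in\Xi$, and therefore for all $x\in\bG(\bar k)$. This proves \eqref{eqsupp}.

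Now suppose that $\varphi(h)\neq0$ for some $h\notin C$. Then $E(h)\neq0$, and $E(h^{-1})=E(h)^*$ gives $\tau((E(h)E(h^{-1}))^n)>0$ for all $n$. By \eqref{eqsupp}, $\Sigma$ contains $\bigcup_n([h][h]^{-1})^n$. This is an infinite normal subgroup of $\bG(\bar k)$, so it is Zariski dense, a contradiction.
\end{proof}

The splitting in the following proof goes back to \cite{segneu}.

\begin{lem}\label{split}
Let $\varphi$ be a character of $\Gamma$ which is continuous on a generic set. Then there is a central projection $z\in M$ such that $\varphi_z$ is continuous and $\varphi_{1-z}$ is induced from the center.
\end{lem}

\begin{proof}
The vectors $\xi\in\HH$ for which $g\mapsto\pi(g)\xi$ is continuous form a closed subspace, which is invariant under $\pi(\Gamma)$ and $\pi(\Gamma)'$. Let $z$ be the projection onto it. Clearly, $\varphi_z$ is continuous.

The function $\varphi$ is Haar measurable. So are all matrix coefficients of $\pi$, since they are uniform limits of linear combinations of translates of $\varphi$. For $F\in L^1(\Gamma)$, we may thus define $\xi_F:=\int F(g)\pi(g)\Omega\,dg$ as a weak integral. We have
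$$\|\pi(h)\xi_F-\xi_F\|\leq\|F(h^{-1}\,\cdot\,)-F\|_1\,\|\Omega\|,$$
so that $\xi_F\in z\HH$. Consequently,
$$\int F(g)\varphi_{1-z}(g)\,dg=\langle\xi_F,(1-z)\Omega\rangle=0$$
for all $F$, and $\varphi_{1-z}$ vanishes almost everywhere. On the given generic set, $\varphi_{1-z}=\varphi-\varphi_z$ is continuous, so it vanishes there identically. Now Lemma \ref{zariski} applies.
\end{proof}

\subsection{The main proposition}

Let $X$ and $Y$ be sets. We say that a kernel $\kappa\colon X\times Y\to\C$ is \emph{contractive} if there are vectors $\xi_x,\eta_y$ in the unit ball of a Hilbert space with $\kappa(x,y)=\langle\xi_x,\eta_y\rangle$. For example, if $\varphi$ is a normalized character, then $\varphi(v^{-1}u)=\langle\pi(u)\Omega,\pi(v)\Omega\rangle$ is contractive.

\begin{prop}\label{main}
Let $R$ be a valuation ring whose maximal ideal $\fm$ is not principal, and set $D:=1+\fm$. Let $F\colon D\to\C$ be a function such that the kernel
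$$\kappa\big((r,t),(r',s)\big):=F\big(rr'(t-s)\big)$$
is contractive on $X\times Y$, where $X:=D\times D$ and $Y:=D\times\fm$. Then $F$ is constant.
\end{prop}

\begin{proof}
The assumption on $\fm$ means that $\fm\neq0$ and that every element of $\fm$ lies in $\beta\fm$ for some $\beta\in\fm$. Consider the solvable group $B:=D\times\fm\times D$ with multiplication
$$(a,b,c)(a',b',c')=(aa',ab'+b,cc').$$
It acts on $X$ and on $Y$ by
$$(a,b,c)(r,t):=(ca^{-1}r,\,at+b),\qquad(a,b,c)(r',s):=(c^{-1}r',\,as+b).$$
The action on $X$ is transitive, and $\kappa(gx,gy)=\kappa(x,y)$ for all $g\in B$.

The inner products of the vectors representing $\kappa$ define a positive semi-definite kernel $L$ on the disjoint union $X\sqcup Y$, bounded by one. We replace $L(w,w')$ by the value of a right invariant mean on the function $g\mapsto L(gw,gw')$ on $B$. The new kernel is positive semi-definite, bounded by one and $B$-invariant, and it still agrees with $\kappa$ on $X\times Y$. Hence, we may assume that there is a unitary representation $\sigma$ of $B$ with $\sigma(g)\xi_x=\xi_{gx}$ and $\sigma(g)\eta_y=\eta_{gy}$.

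For $\beta\in\fm$, we define normal subgroups of $B$ by
$$U:=\{(1,b,1)\mid b\in\fm\}\quad\mbox{and}\quad U_\beta:=\{(1,b,1)\mid b\in\beta\fm\}.$$
Let $p$ and $p_\beta$ be the projections onto their invariant vectors. These projections commute with $\sigma(B)$. We set $\zeta_x:=p^\perp\xi_x$, so that $\sigma(g)\zeta_x=\zeta_{gx}$. By transitivity, the number
$$\delta(\beta):=\|p_\beta\zeta_x\|^2$$
does not depend on $x\in X$. The groups $U_\beta$ form a chain with union $U$. Thus, the $p_\beta$ decrease strongly to $p$, and $\inf_{\beta\in\fm}\delta(\beta)=0$.

Let $x=(r,t)$ and $x'=(r',t')$ be points of $X$, and put $\beta:=t'-t$. For every $a\in D$, the element $(a,(1-a)t,a)\in B$ fixes $x$ and sends $x'$ to $(r',t'+(a-1)\beta)$. Therefore,
$$\langle\zeta_x,\zeta_{x'}\rangle=\langle\zeta_x,\sigma(u)\zeta_{x'}\rangle,\quad\forall u\in U_\beta.$$
Taking convex combinations, we may replace $\sigma(u)$ by $p_\beta$. This yields
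\begin{equation}\label{eqmix}
|\langle\zeta_{(r,t)},\zeta_{(r',t')}\rangle|\leq\delta(t'-t).
\end{equation}

Now fix $t\in D$ and $\varepsilon>0$. Choose a non-zero $\beta_1\in\fm$ with $\delta(\beta_1)\leq\varepsilon$, and then $\beta_2,\beta_3,\ldots\in\fm$ with $\beta_i\in\beta_{i+1}\fm$. Put $a_i:=1+\beta_i$. The element $(a_i,0,1)$ fixes $y_0:=(1,0)\in Y$ and sends $(1,t)\in X$ to $x_i:=(a_i^{-1},a_it)$. Hence,
$$\langle\zeta_{x_i},\eta_{y_0}\rangle=\langle\zeta_{(1,t)},\eta_{y_0}\rangle,\quad\forall i\in\N.$$
For $i<j$, the difference $a_jt-a_it$ is a unit multiple of $\beta_j$. So \eqref{eqmix} gives $|\langle\zeta_{x_i},\zeta_{x_j}\rangle|\leq\delta(\beta_j)\leq\varepsilon$. Since $\varepsilon$ was arbitrary, Lemma \ref{orth} shows that $\langle\zeta_{(1,t)},\eta_{y_0}\rangle=0$. We conclude that
$$F(t)=\langle\xi_{(1,t)},\eta_{y_0}\rangle=\langle p\,\xi_{(1,t)},\eta_{y_0}\rangle.$$
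The points $(1,t)$ lie in a single $U$-orbit, so the right side does not depend on $t$.
\end{proof}

For local fields, the proposition turns into an automatic continuity result.

\begin{cor}\label{equi}
Let $(x,y)\mapsto x\cdot y$ be a non-degenerate pairing of two-dimensional $k$-vector spaces $V_1$ and $V_2$, and let $O_i\subset V_i$ be open. Let $\mathcal F$ be the set of functions $f\colon k\to\C$ for which $f(x\cdot y)$ is contractive on $O_1\times O_2$. If $x_0\in O_1$, $y_0\in O_2$ and $z_0:=x_0\cdot y_0\neq0$, then $\mathcal F$ is equicontinuous at $z_0$.
\end{cor}

\begin{proof}
Otherwise there are $\varepsilon>0$, functions $f_n\in\mathcal F$ and elements $\theta_n\to1$ in $k$ with
\begin{equation}\label{eqjump}
|f_n(z_0\theta_n)-f_n(z_0)|\geq\varepsilon,\quad\forall n\in\N.
\end{equation}
Pick $w\neq0$ with $w\cdot y_0=0$ and put $x_1:=x_0+w$. Since $z_0\neq0$, the vectors $x_0,x_1$ form a basis of $V_1$. Define $y_1\in V_2$ by $x_0\cdot y_1=-z_0$ and $x_1\cdot y_1=0$. Then, for all $r,r',t,s\in k$,
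\begin{equation}\label{eqpair}
\big(r(x_0+(t-1)x_1)\big)\cdot\big(r'(y_0+sy_1)\big)=z_0\,rr'(t-s).
\end{equation}

Let $\omega$ be a non-principal ultrafilter on $\N$. In the ultrapower of the field $k$, the classes of bounded sequences form a valuation ring $R$. Its maximal ideal $\fm$ consists of the classes of sequences tending to zero along $\omega$. It is not principal, since any such sequence is a product of two others. We define
$$F\colon1+\fm\to\C,\qquad F((t_n)_n):=\lim_{n\to\omega}f_n(z_0t_n).$$
Suppose that $(r_n)$, $(r_n')$, $(t_n)$ represent elements of $1+\fm$ and that $(s_n)$ represents an element of $\fm$. For $\omega$-almost all $n$, the corresponding vectors on the left of \eqref{eqpair} lie in $O_1$ and $O_2$. Hence, the kernel $F(rr'(t-s))$ is represented by vectors in the unit ball of the ultraproduct of the Hilbert spaces attached to the $f_n$. By Proposition \ref{main}, $F$ is constant. This contradicts \eqref{eqjump}.
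\end{proof}

\subsection{The case of quaternion algebras}

If $\bG$ is of type $A_1$, then $\bG(k)=SL_1(Q)$ is the group of elements of reduced norm one in a quaternion algebra $Q$ over $k$, which may be split. We denote the reduced trace by $\tr$. Let $\mathcal C(\Gamma)$ be the set of class functions $\psi$ on $\Gamma$ for which the kernel $(u,v)\mapsto\psi(v^{-1}u)$ is contractive. It contains all normalized characters.

\begin{prop}\label{quat}
Let $\Gamma\subset SL_1(Q)$ be a compact open subgroup. Then $\mathcal C(\Gamma)$ is equicontinuous at every $g\in\Gamma$ with $\tr(g)\notin\{0,2,-2\}$.
\end{prop}

\begin{proof}
The element $g$ is regular semi-simple. Let $\bT$ be the torus containing it. Two elements of $\bT(k)$ with the same trace are equal or mutually inverse, so the trace is injective on a neighborhood $T_g$ of $g$ in $\bT(k)\cap\Gamma$. The conjugation map $\Gamma\times T_g\to\Gamma$ is a submersion at $(e,g)$. Its image $N$ is therefore a neighborhood of $g$, and elements of $N$ with the same trace are conjugate in $\Gamma$. Thus, for every $\psi\in\mathcal C(\Gamma)$, there is a function $f_\psi\colon k\to\C$ with $\psi=f_\psi\circ\tr$ on $N$.

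The polar form $(u,v):=\tr(\bar vu)$ of the reduced norm is symmetric and non-degenerate, and $(u,v)=\tr(v^{-1}u)$ for $u,v\in\Gamma$. The three-dimensional space $g^\perp$ is not a union of two proper subspaces. So there is $n_1\in g^\perp$ with $(n_1,1)\neq0$ and $n_1\notin k+kg$. Since $1,g,n_1$ are linearly independent, there is also $n_2\in Q$ with
$$(n_2,1)=(n_2,n_1)=0\quad\mbox{and}\quad(n_2,g)\neq0.$$
The form induces a non-degenerate pairing between the planes
$$V_1:=n_1^\perp/kn_2\quad\mbox{and}\quad V_2:=n_2^\perp/kn_1.$$
Let $x_0\in V_1$ and $y_0\in V_2$ be the classes of $g$ and $1$. Note that $x_0\cdot y_0=\tr(g)\neq0$.

The derivative of the reduced norm at $g$ in the direction $n_2$ is $(g,n_2)\neq0$. By the implicit function theorem, the points $x$ of an open neighborhood $O_1$ of $x_0$ have lifts $u(x)\in n_1^\perp$ of norm one, depending continuously on $x$, with $u(x_0)=g$. Since $(1,n_1)\neq0$, we similarly obtain lifts $v(y)\in n_2^\perp$ of norm one on an open neighborhood $O_2$ of $y_0$, with $v(y_0)=1$. After shrinking $O_1$ and $O_2$, we have $u(x),v(y)\in\Gamma$ and $v(y)^{-1}u(x)\in N$. Then
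$$f_\psi(x\cdot y)=\psi\big(v(y)^{-1}u(x)\big)$$
is contractive on $O_1\times O_2$, for all $\psi\in\mathcal C(\Gamma)$. By Corollary \ref{equi}, the functions $f_\psi$ are equicontinuous at $\tr(g)$, and the assertion follows.
\end{proof}

\subsection{Characters on compact Lie groups}

We can now prove our first main result.

\begin{thm}\label{lie}
Let $G$ be a compact connected Lie group with simple Lie algebra, and let $\varphi$ be any character of $G$. Then there is a central projection $z\in M$ such that $\varphi_z$ is continuous and $\varphi_{1-z}$ is induced from the center. In particular, if $\varphi$ is extremal, then either
\begin{enumerate}
\item $\varphi$ is the normalized trace of a continuous irreducible representation, or
\item $\varphi$ is induced from the center of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Pulling $\varphi$ back to the universal cover does not change $M$, so we may assume that $G$ is simply connected. We may also assume that $\varphi$ is normalized. Let $T$ be a maximal torus and let $\alpha_1,\dots,\alpha_l$ be simple roots. Let $\iota_j\colon SU(2)\to G$ be the associated homomorphisms, and write $\alpha_j^\vee(w):=\iota_j(\diag(w,\bar w))$ for $|w|=1$.

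Fix $t_0\in T$ with $\alpha(t_0)\neq\pm1$ for all roots $\alpha$. We claim that $\varphi|_T$ is continuous at $t_0$. Every element of $T$ close to $t_0$ has the form $t_0\alpha_1^\vee(w_1)\cdots\alpha_l^\vee(w_l)$ with all $w_j$ close to $1$. It therefore suffices to show that, for each $j$,
\begin{equation}\label{eqstep}
\varphi(t\alpha_j^\vee(w))-\varphi(t)\to0\quad\mbox{as}\quad(t,w)\to(t_0,1).
\end{equation}
Let $b(t)$ be a continuous square root of $\alpha_j(t)$ near $t_0$. The element $s:=t\alpha_j^\vee(b(t))^{-1}$ lies in the kernel of $\alpha_j$, so it commutes with the image of $\iota_j$. Hence, $\psi_t(h):=\varphi(s\iota_j(h))$ is a class function on $SU(2)$. It belongs to $\mathcal C(SU(2))$, since
$$\psi_t(v^{-1}u)=\langle\pi(s\iota_j(u))\Omega,\pi(\iota_j(v))\Omega\rangle.$$
The two terms in \eqref{eqstep} are the values of $\psi_t$ at the diagonal matrices with first entries $b(t)w$ and $b(t)$. Both matrices tend to $\diag(b(t_0),\overline{b(t_0)})$. The trace of this matrix is not $0$ or $\pm2$, because $b(t_0)^2\neq\pm1$. So \eqref{eqstep} follows from Proposition \ref{quat}, and the claim is proved.

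Let $W\subset G$ be the set of conjugates of all such elements $t_0$. The conjugation map $G\times T\to G$ is a continuous surjection of compact spaces, so $\varphi$ is continuous at every point of $W$. Let $\Delta(g)$ be the coefficient of $X^l$ in $\det(X+1-\Ad(g))$. On $T$, it equals $\prod_\alpha(1-\alpha(t))$. Thus $W=\{g\mid\Delta(g^2)\neq0\}$ is generic, and Lemma \ref{split} provides the projection $z$.

If $\varphi$ is extremal, then $M$ is a factor and $z\in\{0,1\}$. It remains to note that a continuous factor representation of a compact group is a multiple of an irreducible one.
\end{proof}

Bekka's theorem \cite{bekka2} says in particular that, on a connected non-compact simple Lie group with trivial center, every normalized character is a convex combination of $1$ and $\delta_e$. Combining the two results, we obtain the following.

\begin{cor}
Every extremal character of a connected Lie group with simple Lie algebra is either induced from the center or the normalized trace of a continuous finite-dimensional representation.
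\end{cor}

\begin{proof}
Only the non-compact case remains. The center $Z$ acts by scalars in $\pi$, so $|\varphi|^2$ descends to the adjoint group. Hence, $|\varphi|^2=t+(1-t)1_Z$ for some $t\in[0,1]$. If $t=0$, then $\varphi$ is induced from $Z$. If $t>0$, then $\pi\otimes\bar\pi$ has a non-zero invariant vector, so the factor $M$ is finite-dimensional. The GNS-representation of $|\varphi|^2$ is then finite-dimensional too, which forces $t=1$. Thus $\pi$ is scalar, and it is trivial because the group is perfect.
\end{proof}

\subsection{Characters over non-archimedean fields}

Let now $k$ be non-archimedean. By Bruhat--Tits theory, if $\bG$ is anisotropic, then $\bG(k)=SL_1(D)$ for a central division algebra $D$ over $k$. This group is compact and of type $A$, so our second main result covers it in every characteristic.

\begin{thm}\label{padic}
Let $k$ be a non-archimedean local field, let $\bG$ be a simply connected, absolutely almost simple $k$-group, and let $\Gamma\subset\bG(k)$ be a compact open subgroup. If $k$ has characteristic two, assume that $\bG$ is of type $A$. Then every character of $\Gamma$ is the sum of a continuous character and a character induced from the center. In particular, an extremal character either
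\begin{enumerate}
\item factorizes through the quotient by an open normal subgroup, or
\item is induced from $C\subset\Gamma$.
\end{enumerate}
\end{thm}

A division algebra of odd degree contains no quaternion algebra, so we cannot reduce to type $A_1$ as before. We use a dense arithmetic subgroup instead, together with the following theorem of Bader, Boutonnet and Houdayer \cite{bbh}, which builds on \cite{pet,bh,bbhp}. See also \cite[Theorem 1.3]{dgghl}.

\begin{thm}[\cite{bbh}]\label{lattice}
Let $\Lambda$ be an irreducible lattice in a finite product of groups $\bG_i(k_i)$, where each $\bG_i$ is almost simple of rank at least two over a local field $k_i$. Then every extremal character of $\Lambda$ is finite-dimensional or induced from the center.
\end{thm}

\begin{lem}\label{arith}
Suppose that $\bG$ has absolute rank at least two. Then there are a countable dense subgroup $\Lambda\subset\Gamma$, a maximal $k$-torus $\bT$ and an element $a\in\Lambda\cap\bT(k)$ such that
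\begin{enumerate}
\item $\alpha(a^n)\neq1$ for all roots $\alpha$ of $\bT$ and all $n\neq0$, and
\item every character of $\Lambda$ is the sum of countably many finite-dimensional characters and a character supported on $\Lambda\cap C$.
\end{enumerate}
\end{lem}

\begin{proof}
We first recall why $\bG$ is defined over a dense global subfield $K\subset k$. Let $\mathbf A\subset GL_N$ be the automorphism group of the split form of $\bG$, which is smooth. The forms over a field are parametrized by the $GL_N$-orbits on the rational points of the smooth variety $GL_N/\mathbf A$. Over $k$, these orbits are open. By Hensel's lemma, each of them contains a point which is algebraic over any given dense global subfield. This provides $K$, and $k=K_v$ for a place $v$. If $k$ is $p$-adic, we adjoin $\sqrt{1-p^3}\in k$, so that $K$ has no real places.

Let $\bT$ be a maximal $K$-torus and let $L/K$ be a finite Galois extension splitting it. Choose two finite places $w_1,w_2\neq v$ which split completely in $L$. Let $S$ consist of $w_1,w_2$ and the archimedean places. Fix a compact open subgroup of the restricted product of the groups $\bG(K_w)$, $w\notin S\cup\{v\}$. Let $\Lambda$ be the group of elements of $\bG(K)$ which lie in this subgroup and in $\Gamma$.

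By strong approximation, $\Lambda$ is dense in $\Gamma$. By reduction theory, it is an irreducible lattice in $\prod_{w\in S}\bG(K_w)$, see \cite[I.3.2 and II.6.8]{margulis} for both facts. All factors are split of rank at least two. So $\Lambda$ has Property (T), and hence only countably many finite-dimensional irreducible unitary representations \cite{wang}. Every normalized character of $\Lambda$ is an integral of extremal ones \cite{thoma}, so (2) follows from Theorem \ref{lattice}.

For (1), fix a place $\tilde w$ of $L$ above $w_1$. By finiteness of the class number, there is $x\in L^\times$ which has positive valuation at $\tilde w$ and is a unit at all other finite places not above $w_2$. Let $\nu$ be a cocharacter of $\bT$ with $\langle\alpha,\nu\rangle\neq0$ for all roots, and let $a\in\bT(K)$ be the product of the Galois conjugates of $\nu(x)$. Since $w_1$ splits completely, $\tilde w(\alpha(a))=\langle\alpha,\nu\rangle\,\tilde w(x)\neq0$, which gives (1). Since $x$ is a unit at the places outside $S$, some positive power of $a$ lies in $\Lambda$. We replace $a$ by this power.
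\end{proof}

\begin{proof}[Proof of Theorem \ref{padic}]
Let $\varphi$ be a normalized character. We construct a central projection $z$ as in Theorem \ref{lie}, and the statement about extremal characters then follows as before. In type $A_1$, the projection is provided by Proposition \ref{quat} and Lemma \ref{split}. In all other cases, we take $\Lambda$, $\bT$ and $a$ from Lemma \ref{arith}. We put $T_0:=\bT(k)\cap\Gamma$ and write $\ft$ for the Lie algebra of $\bT$. We will use twice that a $\Lambda$-invariant subspace of $\fg$ is $\bG$-invariant, by Zariski density, and hence an ideal.

The vectors $\pi(g)\Omega$ span $\HH$, and each of them defines the positive definite function $\varphi|_\Lambda$ on $\Lambda$. By Lemma \ref{arith}(2), it follows that $\HH=\HH_1\oplus\HH_2$ as a representation of $\Lambda$, where $\HH_1$ is a sum of finite-dimensional representations and all matrix coefficients of $\HH_2$ vanish at infinity. In particular, $\pi(a^n)\to0$ weakly on $\HH_2$, so $\HH_1$ is the closed span of the eigenvectors of $\pi(a)$. Hence, $\HH_1$ is invariant under $\pi(T_0)$ and $\pi(\Gamma)'$, as well as under $\pi(\Lambda)$.

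Our assumption on the characteristic ensures that no root has vanishing differential on $\ft$. Indeed, $\langle\alpha,\alpha^\vee\rangle=2$, and in type $A_l$ with $l\geq2$ there is a root $\beta$ with $\langle\alpha,\beta^\vee\rangle=-1$. So an ideal containing $\ft$ contains all root spaces over $\bar k$, and the subspaces $\Ad(\lambda)\ft$, $\lambda\in\Lambda$, span $\fg$. By the implicit function theorem, the subgroup generated by $\Lambda$ and $T_0$ is open. It is also dense, so it equals $\Gamma$. We conclude that the projection $z$ onto $\HH_1$ is central in $M$.

Next, we show that $\varphi_z$ is continuous, following van der Waerden. The function $\ell(g):=\|(\pi(g)-1)z\Omega\|$ is subadditive, symmetric and conjugation invariant. Let $\varepsilon>0$. As $\pi(a)$ has pure point spectrum on $\HH_1$, there is $n\neq0$ such that $\gamma:=a^n$ satisfies $\ell(\gamma)<\varepsilon$. Over $\bar k$, the image of $\Ad(\gamma)-1$ is the sum of all root spaces. Since $\bG$ is simply connected, the root spaces generate $\fg$. Thus, with $d:=\dim\bG$, there are $\lambda_1,\dots,\lambda_d\in\Lambda$ such that the spaces $\Ad(\lambda_i)(\Ad(\gamma)-1)\fg$ span $\fg$. This says that the map
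$$\Gamma^d\to\Gamma,\qquad(x_1,\dots,x_d)\mapsto\prod_{i=1}^d\lambda_i(\gamma x_i\gamma^{-1}x_i^{-1})\lambda_i^{-1}$$
is a submersion at the identity. Its image is a neighborhood of $e$ on which $\ell\leq2d\varepsilon$. So $\ell$ is continuous at $e$, and $\varphi_z$ is continuous.

It remains to treat $\psi:=\varphi_{1-z}$. The representation of $\Lambda$ on $\HH_2$ has no finite-dimensional subrepresentation. By Lemma \ref{arith}(2), $\psi$ therefore vanishes on $\Lambda\setminus C$. Consider the set
$$W:=\{g\in\Gamma\mid\ft+(\Ad(g)-1)\fg=\fg\}.$$
It is defined by a Zariski open condition and contains $a$, so it is generic. For $g\in W$, the map $T_0\times\Gamma\to\Gamma$, $(t,x)\mapsto txgx^{-1}$, is a submersion at $(e,e)$. Its image has non-empty interior, so it contains an element $\lambda\in\Lambda$ which does not normalize $\bT$. Write $\lambda=th$, where $t\in T_0$ and $h$ is conjugate to $g$, and put $h_n:=a^nha^{-n}$. Since $t$ commutes with $a$, we obtain for $j:=n-m\neq0$
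$$\psi(h_m^{-1}h_n)=\psi(h^{-1}a^jha^{-j})=\psi(\lambda^{-1}a^j\lambda a^{-j}).$$
The last commutator lies in $\Lambda$. It is not central, since otherwise $\lambda$ would normalize the connected centralizer of $a^j$, which is $\bT$. Hence, the vectors $\pi(h_n)(1-z)\Omega$ are pairwise orthogonal. Each has inner product $\psi(g)$ with $\Omega$, so $\psi(g)=0$ by Lemma \ref{orth}. Thus $\psi$ vanishes on $W$, and Lemma \ref{zariski} completes the proof.
\end{proof}

\begin{rem}
We have not treated compact open subgroups of groups of other types in characteristic two, nor anisotropic groups over general fields. For the latter, the statement itself has to change. For example, over the field of real Laurent series, $SO(3)$ has an infinite chain of congruence subgroups, and their indicator functions are characters.
\end{rem}

\section{Superrigidity and free actions}\label{super}

In this section, $G$ is a compact connected simple Lie group with trivial center, such as $SO(3)$. We write $\lambda$ for the left regular representation on $\ell^2G$, and $LG:=\lambda(G)''$ for the von Neumann algebra of the discrete group $G$.

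\subsection{Homomorphisms into finite von Neumann algebras}

The following theorem extends van der Waerden's theorem from matrix algebras to finite von Neumann algebras. The regular representation is the only obstruction to continuity.

\begin{thm}
Let $N$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\rho\colon G\to U(N)$ be any homomorphism. Then there is a projection $p\in N$ commuting with $\rho(G)$ such that
\begin{enumerate}
\item the map $g\mapsto\rho(g)p$ is continuous for $\|\cdot\|_2$, and
\item the map $\lambda(g)\mapsto\rho(g)p^\perp$ extends to a normal $*$-homomorphism $LG\to p^\perp Np^\perp$, which is injective unless $p=1$.
\end{enumerate}
In particular, if $\rho(G)''$ is a {\rm II}$_1$-factor, then $\rho$ extends to an isomorphism $LG\cong\rho(G)''$.
\end{thm}

\begin{proof}
The algebra $\rho(G)''$ is identified with the algebra $M$ of the character $\tau\circ\rho$. Let $p$ be the central projection from Theorem \ref{lie}. Then (1) holds, and $\tau(\rho(g)p^\perp)=\tau(p^\perp)\delta_e(g)$. So (2) follows from the uniqueness of the GNS-construction. If $M$ is a II$_1$-factor, then $p\in\{0,1\}$, and $p=1$ would make $M$ finite-dimensional.
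\end{proof}

\subsection{Actions on probability spaces}

The passage from characters to stabilizers was used in \cite{pt} and \cite{dm}. In our situation, the probability space need not be standard, and no regularity in the group variable is required.

\begin{thm}
Let $G$ act by measure-preserving transformations on a probability space $(X,\mu)$, and assume that all sets $\Fix(g)$ are measurable. Then the sets $\Fix(g)$, $g\neq e$, coincide up to null sets. In particular, if the action is ergodic, then either $\mu(\Fix(g))=0$ for all $g\neq e$, or $\mu(\Fix(g))=1$ for all $g$.
\end{thm}

\begin{proof}
For measurable $A\subset X$, put $\varphi_A(g):=\mu(A\cap\Fix(g))$. This is an average of indicator functions of subgroups, so it is positive definite, and $\varphi_X$ is a character. By Theorem \ref{lie}, $\varphi_X$ agrees off the identity with a continuous character $\psi$. Set $t:=\psi(e)$.

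Let $g=\exp(Y)\neq e$ and put $h_n:=\exp(Y/n)$. Then $h_n\neq e$, $h_n\to e$ and $\Fix(h_n)\subset\Fix(g)$. Hence,
$$t\geq\psi(g)=\mu(\Fix(g))\geq\lim_n\psi(h_n)=t.$$
This shows that $\varphi_X=t+(1-t)\delta_e$.

Now take $A:=\Fix(g)$. Since $\varphi_X-\varphi_A=\varphi_{X\setminus A}$ is positive definite, $\varphi_A$ is a diagonal matrix coefficient of $1\oplus\lambda$. So $\varphi_A=c+\theta$, where $c$ is a constant and $\theta$ is positive definite and vanishes at infinity on the discrete group $G$. From $\varphi_A(h_n)=t$ for all $n$, we get $c=t$. From $\varphi_A(e)=t$, we then get $\theta=0$. Thus $\mu(\Fix(g)\cap\Fix(h))=t$ for all $h\neq e$, which is the first assertion. The second follows because the common fixed set is invariant up to null sets.
\end{proof}

The same proof applies to a conjugation invariant probability measure on the set of all subgroups of $G$, with its product $\sigma$-algebra. One replaces $\Fix(g)$ by the set of subgroups containing $g$. Hence, every invariant random subgroup of the abstract group $G$ is a convex combination of the point masses at $\{e\}$ and $G$.

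\section{Positive definite functions on spheres}\label{spheres}

A function $f\colon[-1,1]\to\R$ is called positive definite on $S^d$ if the matrix $(f(\langle x_i,x_j\rangle))_{i,j}$ is positive semi-definite for all finite families of points $x_i\in S^d$. Equivalently, applying $f$ entrywise preserves positivity of all real correlation matrices of rank at most $d+1$. Let $P_n^{(d)}$ be the Gegenbauer polynomial of degree $n$ and index $(d-1)/2$, normalized by $P_n^{(d)}(1)=1$. Schoenberg \cite{schoenberg} proved that the \emph{continuous} positive definite functions on $S^d$ are exactly the series $\sum_nc_nP_n^{(d)}$ with $c_n\geq0$ and $\sum_nc_n<\infty$.

\begin{thm}\label{schoen}
Let $d\geq3$. An arbitrary function $f\colon[-1,1]\to\R$ is positive definite on $S^d$ if and only if
$$f=\sum_{n\geq0}c_nP_n^{(d)}+a\,1_{\{1\}}+b\,1_{\{-1\}}$$
with $c_n\geq0$, $\sum_nc_n<\infty$ and $a\geq|b|$. In particular, every such function is continuous on $(-1,1)$.
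\end{thm}

\begin{proof}
The kernel defined by $a1_{\{1\}}+b1_{\{-1\}}$ is a direct sum of blocks $\left(\begin{smallmatrix}a&b\\b&a\end{smallmatrix}\right)$, one for each pair of antipodal points. So the condition is sufficient.

Conversely, let $f$ be positive definite on $S^d$, and hence on $S^3$. Viewing $S^3=SU(2)$ as the unit quaternions, we have $\langle u,v\rangle={\rm Re}(v^{-1}u)$. Thus $g\mapsto f({\rm Re}\,g)$ is a character of $SU(2)$. By Theorem \ref{lie}, we can write $f=f_0+a1_{\{1\}}+b1_{\{-1\}}$, where $f_0$ is continuous and $a\geq|b|$.

By Schoenberg's theorem, it remains to check that $f_0$ is positive definite on $S^d$. Let $x_1,\dots,x_m\in S^d$ and $\lambda_1,\dots,\lambda_m\in\R$. Choose points $x_{i1},\dots,x_{iN}$ near $x_i$ such that no two of the $mN$ points are equal or antipodal. Giving $x_{ir}$ the weight $\lambda_i/N$, we get
$$0\leq\frac1{N^2}\sum_{i,j,r,s}\lambda_i\lambda_jf_0(\langle x_{ir},x_{js}\rangle)+\frac aN\sum_i\lambda_i^2.$$
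Letting first $x_{ir}\to x_i$ and then $N\to\infty$ yields $\sum_{i,j}\lambda_i\lambda_jf_0(\langle x_i,x_j\rangle)\geq0$.
\end{proof}

\begin{rem}
Corollary \ref{equi} also applies to real hyperbolic space of dimension at least three. For $x,y$ in the open set $\{(x_0,x_1)\mid x_0>\sqrt{1+x_1^2}\}$, the points
$$\Big(x_0,x_1,\sqrt{x_0^2-x_1^2-1},0\Big)\quad\mbox{and}\quad\Big(y_0,y_1,0,\sqrt{y_0^2-y_1^2-1}\Big)$$
lie on the hyperboloid. The hyperbolic cosine of their distance is $x_0y_0-x_1y_1$, and it takes all values in $(1,\infty)$. Hence, every positive definite function of the hyperbolic distance is continuous on $(0,\infty)$.
\end{rem}

\begin{rem}
Automatic continuity fails for $d=1$, as one sees from the real part of a discontinuous homomorphism $S^1\to S^1$. We do not know whether Theorem \ref{schoen} holds for $d=2$. Our argument uses four coordinates: two carry the pairing, and one more is needed to normalize each of the two vectors.
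\end{rem}

\begin{thebibliography}{99}

\bibitem{bbh} U.~Bader, R.~Boutonnet and C.~Houdayer, \emph{Charmenability of higher rank arithmetic groups}, Ann. H. Lebesgue \textbf{6} (2023).

\bibitem{bbhp} U.~Bader, R.~Boutonnet, C.~Houdayer and J.~Peterson, \emph{Charmenability of arithmetic groups of product type}, Invent. Math. \textbf{229} (2022).

\bibitem{bekka1} B.~Bekka, \emph{Operator-algebraic superrigidity for $SL_n(\Z)$, $n\geq3$}, Invent. Math. \textbf{169} (2007).

\bibitem{bekka2} B.~Bekka, \emph{Character rigidity of simple algebraic groups}, Math. Ann. \textbf{378} (2020); arXiv:1908.06928.

\bibitem{bh} R.~Boutonnet and C.~Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES \textbf{133} (2021).

\bibitem{bf} M.~Bo\.zejko and G.~Fendler, \emph{Herz--Schur multipliers and completely bounded multipliers of the Fourier algebra of a locally compact group}, Boll. Un. Mat. Ital. A (6) \textbf{3} (1984).

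\bibitem{cr} J.~P.~R.~Christensen and P.~Ressel, \emph{Positive definite kernels on the complex Hilbert sphere}, Math. Z. \textbf{180} (1982).

\bibitem{cp} D.~Creutz and J.~Peterson, \emph{Character rigidity for lattices and commensurators}, Amer. J. Math. \textbf{146} (2024).

\bibitem{dgghl} A.~Dogon, M.~Glasner, Y.~Gorfine, L.~Hanany and A.~Levit, \emph{Non-uniform higher-rank lattices are character rigid}, arXiv:2507.21862.

\bibitem{dm} A.~Dudko and K.~Medynets, \emph{Finite factor representations of Higman--Thompson groups}, Groups Geom. Dyn. \textbf{8} (2014).

\bibitem{kallman} R.~R.~Kallman, \emph{Every reasonably sized matrix group is a subgroup of $S_\infty$}, Fund. Math. \textbf{164} (2000).

\bibitem{kir} A.~A.~Kirillov, \emph{Positive definite functions on a group of matrices with elements from a discrete field}, Dokl. Akad. Nauk SSSR \textbf{162} (1965).

\bibitem{laff} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008).

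\bibitem{lds} V.~Lafforgue and M.~de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011).

\bibitem{margulis} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{pet} J.~Peterson, \emph{Character rigidity for lattices in higher-rank groups}, preprint, 2014.

\bibitem{pt} J.~Peterson and A.~Thom, \emph{Character rigidity for special linear groups}, J. Reine Angew. Math. \textbf{716} (2016); arXiv:1303.4007.

\bibitem{schoenberg} I.~J.~Schoenberg, \emph{Positive definite functions on spheres}, Duke Math. J. \textbf{9} (1942).

\bibitem{segneu} I.~E.~Segal and J.~von Neumann, \emph{A theorem on unitary representations of semisimple Lie groups}, Ann. of Math. \textbf{52} (1950).

\bibitem{thoma} E.~Thoma, \emph{\"Uber unit\"are Darstellungen abz\"ahlbarer, diskreter Gruppen}, Math. Ann. \textbf{153} (1964).

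\bibitem{thomas} S.~Thomas, \emph{Infinite products of finite simple groups II}, J. Group Theory \textbf{2} (1999).

\bibitem{vdw} B.~L.~van der Waerden, \emph{Stetigkeitss\"atze f\"ur halbeinfache Liesche Gruppen}, Math. Z. \textbf{36} (1933).

\bibitem{wang} S.~P.~Wang, \emph{On isolated points in the dual spaces of locally compact groups}, Math. Ann. \textbf{218} (1975).

\end{thebibliography}

\end{document}
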